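\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{thme}{Theorem E}

\newcommand{\CA}{\mathcal A}\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\lb}{\overline{\mathcal L}}\newcommand{\hb}{\overline{\mathcal H}}
\newcommand{\eb}{\overline{\mathcal E}}\newcommand{\mb}{\overline{\mathcal M}}
\newcommand{\wb}{\overline\omega}\newcommand{\Kb}{\overline K}
\newcommand{\fb}{\mathfrak b}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
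\newcommand{\hhat}{\widehat h^0}\newcommand{\lhat}{\widehat\ell}
\newcommand{\chihat}{\widehat\chi}\newcommand{\deghat}{\widehat{\deg}\,}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\volhat}{\widehat{\mathrm{vol}}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\hF}{h_{\mathrm{Fal}}}

\begin{document}
\title{The Severi inequality on arithmetic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the geography of arithmetic varieties in Arakelov theory.

Yuan and Zhang \cite{YZ1} bounded the logarithm of the number of effective sections of a hermitian line bundle on an arithmetic surface by about one half of its volume, and by about one quarter for special line bundles. They deduced an inequality between the Faltings height and the self-intersection of the canonical bundle.

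Our first theorem gives bounds of both kinds in every dimension. The second shows that, for varieties of maximal Albanese dimension, the correction terms disappear after twisting by a general torsion line bundle. For the canonical bundle this gives the main result, an arithmetic Severi inequality with the optimal constant. Over function fields, the same proof extends the relative Severi inequality of Hu and Zhang \cite{HZ} to families whose Albanese varieties move.

We fix a number field $K$ and put $\kappa=[K:\QQ]$. We denote by $\CX$ a normal integral scheme, projective and flat over $O_K$, whose generic fiber $X$ is smooth and geometrically connected of dimension $n\geq1$. Metrics are continuous and invariant under complex conjugation. Tensor products are written additively. The generic fibers of $\CL,\CH,\dots$ are $L,H,\dots$.

\subsection{Effective bound on arbitrary arithmetic varieties}

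A section of a hermitian line bundle $\lb$ on $\CX$ is \emph{effective} if its supremum norm is at most $1$. Let $\hhat(\lb)$ be the logarithm of the number of effective sections, and let
$$
\volhat(\lb)=\lim_{k\to\infty}\frac{(n+1)!}{k^{n+1}}\,\hhat(k\lb).
$$
The limit exists by \cite{Ch1}, so the volume extends to $\QQ$-line bundles by homogeneity.

We call a hermitian line bundle $\hb$ \emph{free} if its effective sections generate $H$ on $X$. An example is the pull-back of $\CO(1)$, with the Fubini--Study metric, under a morphism to a projective space. We call $L$ \emph{special with respect to $H$} if
$$
L\cdot H^{n-1}\leq K_X\cdot H^{n-1}.
$$
For nef $H$, this holds whenever $K_X-L$ is pseudo-effective.

\begin{thma}
Let $\lb$ be any hermitian line bundle on $\CX$, and let $\hb$ be a free one with $H^n>0$. Put $r=\kappa\,h^0(X,L)$.
\begin{itemize}
\item[(1)] One has
$$
\hhat(\lb)\leq\frac{1}{(n+1)!}\,\volhat(\lb+n\hb)+r\log6.
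$$
\item[(2)] If $L$ is special with respect to $H$, then
$$
\hhat(\lb)\leq\frac{1}{2\,(n+1)!}\,\volhat(\lb+(n+1)\hb)+r\log6.
$$
\end{itemize}
\end{thma}

Part (1) is a variant of the bounds in \cite{YZ2} and \cite{Ch2}. The new point is the factor $2$ in part (2), which is an arithmetic Clifford theorem in arbitrary dimension.

\subsection{Effective bound on irregular arithmetic varieties}

Let $a:X\to A$ be a morphism to an abelian variety of dimension $q$ over $K$. A torsion point $\alpha\in A^\vee(\Kb)$ gives a rigidified line bundle on $A_{\Kb}$. We also write $\alpha$ for its pull-back to $X_{\Kb}$. If $N$ kills the point, the line bundle $N\alpha$ is canonically trivial.

Let $F/K$ be a finite extension over which $\alpha$ is defined, and let $\CX_F$ be the normalization of $\CX\otimes_{O_K}O_F$. A section $s$ of $L+\alpha$ on $X_F$ is \emph{integral} if $s^N$ extends to a section of $N\CL$ on $\CX_F$. We put $\|s\|=\|s^N\|^{1/N}$. The integral sections form an $O_F$-lattice $H^0(\CX_F,\CL+\alpha)$.

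Since $F$ grows with $\alpha$, we measure linear series by slopes instead of counting them. A \emph{small module} of $\lb+\alpha$ is a nonzero hermitian $O_F$-module $\eb$, for some $F$ as above, such that $\CE\subset H^0(\CX_F,\CL+\alpha)$ and
$$
\|s\|_{\sigma,\sup}\leq\|s\|_{\CE,\sigma}
\quad\text{for all }\sigma:F\hookrightarrow\CC,\ s\in\CE\otimes_\sigma\CC.
$$
Its slope is $\deghat\eb/([F:\QQ]\,\rank\CE)$, and $\mu_{\min}(\eb)$ is the least slope of a nonzero torsion-free quotient. Let
$$
V^t_\alpha\subset H^0(X_{\Kb},L+\alpha)
$$
be the span of all small modules with $\mu_{\min}>t$. Define
$$
\lhat(\lb,\alpha)=\kappa\int_0^\infty\dim V^t_\alpha\,dt.
$$
The space $V^t_\alpha$ contains every integral section of supremum norm less than $e^{-t}$, over every $F$. Thus $\lhat$ bounds the normalized sum of the positive logarithmic successive minima. It also bounds $\hhat$ up to $r\log 6$, and it bounds degrees of small modules; see Proposition \ref{compare}.

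\begin{thmb}
Assume that $a$ is generically finite onto its image. Let $H=a^*\Theta$, with $\Theta$ ample and base-point-free on $A$. Let $\lb$ be any hermitian line bundle on $\CX$. Put $(e,c)=(2,n+1)$ if $L$ is special with respect to $H$, and $(e,c)=(1,n)$ otherwise.
\begin{itemize}
\item[(1)] If $\hb$ is free with generic fiber $H$, then for every $N\geq1$,
$$
\frac1{N^{2q}}\sum_{\alpha\in A^\vee[N]}\lhat(\lb,\alpha)
\leq\frac1{e\,(n+1)!}\,\volhat\Big(\lb+\frac{c}{N^2}\hb\Big).
$$
\item[(2)] For every $\epsilon>0$ there is a dense open subset $U\subset A^\vee_{\Kb}$ such that every torsion point $\alpha\in U$ satisfies
$$
\lhat(\lb,\alpha)\leq\frac1{e\,(n+1)!}\,\volhat(\lb)+\epsilon.
$$
\end{itemize}
\end{thmb}

No positivity of $\lb$ and no condition on the reduction of $X$ or $A$ is assumed. If $A$ is geometrically simple, Raynaud's theorem \cite{Ra} shows that (2) excludes only finitely many torsion points for each $\epsilon$.

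\subsection{The canonical bundle}

Keep $a$ generically finite onto its image, and assume that $\CX$ is Gorenstein, for instance regular. Let $\wb$ be the dualizing sheaf $\omega=\omega_{\CX/O_K}$ with any metric. Put $\chi=\chi(X,K_X)$. By the generic vanishing theorem \cite{GL}, for $\alpha$ in a dense open subset of $A^\vee$, the bundle $K_X+\alpha$ has no higher cohomology and $h^0(K_X+\alpha)=\chi$.

Twisted $n$-forms have a natural norm $\|s\|_{\rm nat}^2=\int_{X_\sigma(\CC)}|s\wedge\bar s|$, formed with the flat metric of $\alpha$. Define the twisted Faltings height and its generic value by
\begin{align*}
\hF(\alpha)&=\sup_F\frac1{[F:K]}\,\deghat\big(H^0(\CX_F,\omega+\alpha),\|\cdot\|_{\rm nat}\big),\\
\chihat_a(\CX)&=\inf_U\ \sup_{\alpha\in U\text{ torsion}}\hF(\alpha),
\end{align*}
where $U$ runs over the dense open subsets of $A^\vee_{\Kb}$. These numbers do not depend on the metric of $\wb$. The invariant $\chihat_a(\CX)$ is the arithmetic counterpart of $\chi$. Over a function field, when $A$ has good reduction, it is the relative Euler characteristic; see \S\ref{ff}.

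The metric is compared with the natural norm by
$$
\gamma=\sum_{\sigma:K\hookrightarrow\CC}\gamma_\sigma,\qquad
\gamma_\sigma=\log\ \sup_{\alpha,\,s}\frac{\|s\|_{\sup}}{\|s\|_{\rm nat}}.
$$
Here $\alpha$ is torsion and $s$ is a nonzero section of $K_X+\alpha$ on $X_\sigma(\CC)$. The supremum is finite, so one can always rescale the metric to make $\gamma=0$.

\begin{thmc}[Arithmetic Severi inequality]
With the notation above,
$$
\volhat(\wb)\ \geq\ 2\,(n+1)!\,\big(\chihat_a(\CX)-\chi\,\gamma\big).
$$
In particular, if $\wb$ is nef and $\gamma=0$, then
$\wb^{\,n+1}\geq2\,(n+1)!\,\chihat_a(\CX)$.
\end{thmc}

The inequality contains neither the discriminant of $K$ nor a term of the form $d\log d$. Both occur in \cite[Corollary E]{YZ1}. The next theorem shows that its constant is optimal.

\begin{thmd}
For every $n\geq1$ there are a number field $K$ and a sequence $(\CX_j,a_j,\wb_j)$ as in Theorem C, with geometrically reduced fibers and with $\wb_j$ nef, for which both sides of the inequality tend to infinity and their difference stays bounded.
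\end{thmd}

Finally we state the geometric result.

\begin{thme}
Let $f:\CY\to B$ be a fibration from a smooth projective complex variety of dimension $n+1\geq2$ onto a smooth curve, with general fiber $Y_b$. Assume that there is a $B$-morphism from $\CY$ to an abelian scheme over $B$ which is generically finite onto its image. Then
$$
\vol(K_{\CY/B})\geq2\,(n+1)!\,\chi_f,\qquad
\chi_f=\chi(K_\CY)-\chi(K_B)\chi(K_{Y_b}).
$$
\end{thme}

For example, the hypothesis holds for every smooth family of varieties of maximal Albanese dimension, by means of the relative Albanese scheme.

All these inequalities go in the same direction as those of \cite{YZ1}. They do not settle the two deeper questions raised there: the arithmetic Bogomolov--Miyaoka--Yau inequality, and the optimal lower bound for the height of the Gross--Schoen cycle (see \cite{GZ}).

\subsection{Classical Severi inequalities}

For a smooth projective variety of maximal Albanese dimension in characteristic zero, the Severi inequality reads
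$$
\vol(K_X)\geq2\,n!\,\chi(K_X).
$$
It was proved by Pardini \cite{Pa} for surfaces, and by Barja \cite{Ba} and T.~Zhang \cite{ZhT} in all dimensions. Theorem B(2) is the arithmetic form of the Clifford--Severi inequalities of \cite{Ba,BPS}.

Hu and Zhang \cite{HZ} proved the relative inequality, conjectured by Barja, for relatively minimal fibrations whose total space has maximal Albanese dimension. That hypothesis provides a constant abelian scheme in Theorem E, and it has no meaning over a number field. The arithmetic case therefore needs an argument that uses only the generic fiber.

In the arithmetic setting, Bost \cite{Bo} and S.~Zhang \cite{ZhS2} bound heights below by slopes when the embedding is Chow semistable, following Cornalba and Harris \cite{CH}. We assume no stability. The results of \cite{YZ2,Ch2} assume none either, but they do not have the factor $2$ in higher dimension.

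\subsection{Idea of proof}

For $t>0$, we collect the base ideals of the spaces $V_\alpha^t$, for all torsion points $\alpha$ at once, into a single ideal sheaf $\fb_t$ on $X_{\Kb}$. Resolving it gives a decomposition
$$
\pi^*L=M_t+E_t
$$
with $M_t$ nef, $E_t$ effective, and $V^t_\alpha\subset H^0(M_t+\alpha)$ for every $\alpha$.

Infinitely many number fields are involved. However, finitely many small modules generate $\fb_t$, and their powers are no longer twisted. This gives
$$
\volhat(\lb)\geq(n+1)\,\kappa\int_0^\infty M_t^n\,dt.
$$
It remains to bound $h^0(M_t+\alpha)$ by $M_t^n$. The \'etale covers needed for this are taken only over $\Kb$, so their wild ramification over $O_K$ never enters.

Slicing a linear series by slopes is Xiao's method \cite{Xi}. Its arithmetic use is due to Chen \cite{Ch1,Ch2} and Boucksom--Chen \cite{BC}, and it is close to the reduction process of \cite{YZ1}. The geometric estimates in \S4 follow the induction of \cite{YZ2,ZhT} and the covering trick of \cite{Pa}. We include their proofs to obtain the stated constants.

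Small modules are studied in \S2, and the volume bound is proved in \S3. Theorems A and B are proved in \S4, and Theorems C, D and E in \S5.

\section{Some results on small modules}

In \S2 and \S3 the morphism $a$ is arbitrary. For Theorem A we will take $A=0$.

\subsection{Lattice points}

Let $\overline\Lambda$ be a normed free $\ZZ$-module of rank $r$, and let $\hhat(\overline\Lambda)$ be the logarithm of the number of elements of norm at most $1$. The notation $\overline\Lambda(u)$ means that the norm is multiplied by $e^{-u}$, and likewise for hermitian line bundles. We use three known estimates.

First, if $\lambda_1,\dots,\lambda_r$ are the successive minima, Henk \cite{He} proved that the number of elements of norm at most $1$ is at most $2^r\prod_i\lfloor2/\lambda_i+1\rfloor$. Hence
\begin{equation}\label{henk}
\hhat(\overline\Lambda)\leq\sum_i\max\{-\log\lambda_i,0\}+r\log6.
\end{equation}
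Second, for $u\geq0$,
\begin{equation}\label{shift}
\hhat(\overline\Lambda(u))\leq\hhat(\overline\Lambda)+r(u+\log3).
\end{equation}
Third, let $0=u_0\leq\dots\leq u_m$, and suppose that the elements of norm at most $e^{-u_j}$ generate a submodule of rank at least $r_j$. Then
\begin{equation}\label{lower}
\hhat(\overline\Lambda)\geq\sum_{j=1}^m r_j(u_j-u_{j-1})-2r\log r-r\log3.
\end{equation}
The last two estimates are \cite[Propositions 2.1 and 2.3]{YZ1}.

\subsection{Twisted sections}

We check the assertions made in \S1.2. Integrality does not depend on $N$, because $\CX_F$ is normal. Fix a nonzero section $s_0$ of $L+\alpha$, if there is one. The map $s\mapsto s/s_0$ identifies the integral sections with the global sections on $\CX_F$ of the sheaf attached to the Weil divisor $\lfloor\mathrm{div}(s_0^N)/N\rfloor$. So they form an $O_F$-lattice.

Products of integral sections are integral. Integrality and smallness are preserved when $F$ is enlarged. So is the value of $\mu_{\min}$, by the uniqueness of the Harder--Narasimhan filtration and Galois descent.

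\begin{prop}\label{compare}
\begin{itemize}
\item[(1)] $\hhat(\lb)\leq\lhat(\lb,0)+\kappa\,h^0(L)\log6$.
\item[(2)] Every small module $\eb$ of $\lb+\alpha$ over $F$ satisfies
$$\deghat\eb\leq[F:K]\,\lhat(\lb,\alpha).$$
\end{itemize}
\end{prop}

\begin{proof}
(1) If $0\neq s\in H^0(\CX,\CL)$ and $\|s\|_{\sup}<e^{-t}$, then $O_Ks$ with the supremum norms is a small module of slope greater than $t$. Thus $s\in V^t_0$. It follows that at most $\kappa\dim V^t_0$ successive minima of $H^0(\CX,\CL)$ are less than $e^{-t}$. Integrate over $t>0$ and apply \eqref{henk}.

(2) Let $\CE^t$ be the step of the Harder--Narasimhan filtration that collects the slopes greater than $t$. If it is nonzero, it is a small module with $\mu_{\min}>t$. Therefore
$$
\frac{\deghat\eb}{[F:\QQ]}\leq\int_0^\infty\rank\CE^t\,dt\leq\int_0^\infty\dim V^t_\alpha\,dt.\qedhere
$$
\end{proof}

\subsection{Powers of a small module}

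We use the following form of the arithmetic Nakai--Moishezon theorem \cite[Theorems 4.2 and 5.2]{ZhS1}. Let $\mb$ be a relatively ample line bundle with a smooth positive metric, on a projective arithmetic variety with smooth generic fiber. If the heights of all algebraic points are bounded below by a positive constant, then for all large $k$ the effective sections of $k\mb$ span $H^0(kM)$.

\begin{lemma}\label{powers}
Let $\eb$ be a small module of $\lb+\alpha$ over $F$ with $\mu_{\min}(\eb)>t$. For every large $k$ divisible by the order of $\alpha$, the image of $\Sym^k\CE_F$ in $H^0(X_F,kL)$ is spanned by integral sections of supremum norm at most $e^{-kt}$.
\end{lemma}

\begin{proof}
Let $\mathbb P(\CE)$ be the scheme of rank one quotients of $\CE$, and give $\CO(1)$ the Fubini--Study metric. The normalized height of an algebraic point is the slope of a rank one quotient of a base change of $\eb$. So it is at least $\mu_{\min}(\eb)$. Apply the theorem just quoted to $\overline{\CO(1)}(-t)$. For large $k$, the space $\Sym^k\CE_F$ is spanned by elements $P\in\Sym^k\CE$ whose Fubini--Study supremum norms are at most $e^{-kt}$.

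The image of such a $P$ is integral. For $x\in X_\sigma(\CC)$, evaluation at $x$ is a linear map of norm at most $1$ on $\CE\otimes_\sigma\CC$, because $\eb$ is small. Hence $\|P(x)\|\leq e^{-kt}$.
\end{proof}

\section{The key decompositions}

\subsection{Construction}

For $t>0$, let $\fb_t\subset\CO_{X_{\Kb}}$ be the sum of the base ideals of the spaces $V^t_\alpha$, over all torsion points $\alpha$. These ideals decrease as $t$ grows. If $\fb_t\neq0$, choose a birational morphism $\pi:Y\to X_{\Kb}$, with $Y$ smooth and projective, such that $\fb_t\CO_Y=\CO_Y(-E_t)$. Put
$$
M_t=\pi^*L-E_t.
$$
From now on we omit $\pi^*$. Any finite set of values of $t$ can be treated on the same $Y$.

\begin{lemma}\label{decomp}
Assume $\fb_t\neq0$. Then $M_t$ is nef, and every torsion point $\alpha$ satisfies
$$
\dim V^t_\alpha\leq h^0(Y,M_t+\alpha).
$$
If $L$ is special with respect to a nef line bundle $H$ on $X$, then so is $M_t$ on $Y$.
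\end{lemma}

\begin{proof}
Every section in $V^t_\alpha$ vanishes on $E_t$, which gives the inequality. After division by the equation of $E_t$, these sections, for varying $\alpha$, have no common zero on $Y$. Each $\alpha$ is numerically trivial, so $M_t$ is nef. Finally,
$$
M_t\cdot H^{n-1}\leq L\cdot H^{n-1}\leq K_X\cdot H^{n-1}=K_Y\cdot H^{n-1}.\qedhere
$$
\end{proof}

We will often use the following fact: if $P$ and $Q$ are nef and $P-Q$ is effective, then $P^n\geq Q^n$.

\subsection{A lower bound for the volume}

Let $\hb$ be free, and let $b\geq0$ be rational. Put
$$
v_b(t)=(M_t+bH)^n\ \text{ if }\fb_t\neq0,\qquad v_b(t)=0\ \text{ if }\fb_t=0.
$$
This function is nonnegative, nonincreasing, and independent of the choice of $Y$. The function $v_0$ does not depend on $\hb$.

\begin{theorem}\label{volume}
One has
$$
\volhat(\lb+b\hb)\geq(n+1)\,\kappa\int_0^\infty v_b(t)\,dt.
$$
Moreover, $\fb_t=0$ for all large $t$.
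\end{theorem}

\begin{proof}
Write $\lb'=\lb+b\hb$. Fix $0=t_0<t_1<\dots<t_m$ with $\fb_{t_m}\neq0$. Since $v_b$ is monotone, it suffices to prove
\begin{equation}\label{riemann}
\volhat(\lb')\geq(n+1)\,\kappa\,S,\qquad S=\sum_{j=1}^m(t_j-t_{j-1})\,v_b(t_j).
\end{equation}

\subsubsection*{Step 1. Removing the twists}
Since $X_{\Kb}$ is noetherian, each $\fb_{t_j}$ is the sum of the base ideals of finitely many small modules with $\mu_{\min}>t_j$. Choose a finite extension $F/K$ over which all these modules, and a common resolution $Y$, are defined. Put $P_j=M_{t_j}+bH$.

Let $N$ be a large multiple of the denominator of $b$ and of the orders of the twists that occur. The $N$-th symmetric powers of the modules chosen for $t_j$ map to $H^0(Y,NM_{t_j})$, and together they generate this line bundle. Apply Lemma \ref{powers}, and multiply by products of $Nb$ effective sections of $\hb$. We obtain a finite set $W_j$ of integral sections of $N\CL'$, of norm at most $e^{-Nt_j}$, which generate $NP_j$ on $Y$.

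\subsubsection*{Step 2. Filling the linear series}
As $W_j$ generates $NP_j$, the ring $\bigoplus_kH^0(Y,kNP_j)$ is a finite module over the $F$-algebra generated by $W_j$. Choose homogeneous generators of this module. View them as sections of multiples of $L'$ on $X_F$, and multiply them by an integer to make them integral.

Then there is a constant $C\geq0$, independent of $j$ and $k$, such that $H^0(Y,kNP_j)$ is spanned over $F$ by integral sections of norm at most $e^{C-kNt_j}$. Multiply these by a $\ZZ$-basis of $O_F$ and enlarge $C$. The sections of that norm then generate a $\ZZ$-module of rank at least
$$
[F:\QQ]\,h^0(Y,kNP_j)=[F:\QQ]\,\frac{(kN)^n}{n!}\,v_b(t_j)+O(k^{n-1}).
$$
The equality holds because $P_j$ is nef.

Let $\overline\Lambda_k$ be $H^0(\CX_F,kN\CL')$ with the supremum norm. Its rank is $O(k^n)$. By \eqref{lower},
\begin{equation}\label{overF}
\hhat(\overline\Lambda_k(C))\geq[F:\QQ]\,\frac{(kN)^{n+1}}{n!}\,S-O(k^n\log k).
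\end{equation}

\subsubsection*{Step 3. Descent to $K$}
Let $w_1,\dots,w_d\in O_F$ be a basis of $F$ over $K$. The coherent sheaves $\CO_{\CX_F}$ and $\bigoplus_i w_i\CO_\CX$ on $\CX$ agree on the generic fiber. So some integer $D\geq1$ multiplies the first into the second. For $s\in\Lambda_k$, write
$$
Ds=\sum_i w_is_i,\qquad s_i\in H^0(\CX,kN\CL').
$$
For each embedding $\sigma$ of $K$, the matrix $(\tau(w_i))$, with $\tau$ running over the extensions of $\sigma$ to $F$, is invertible. Hence $\|s_i\|_{\sup}\leq e^{C'}\|s\|_{\sup}$, with $C'\geq0$ independent of $k$. Together with \eqref{shift}, this gives
$$
\hhat(\overline\Lambda_k(C))\leq d\,\hhat\big((kN\lb')(C+C')\big)\leq d\,\hhat(kN\lb')+O(k^n).
$$
Compare with \eqref{overF} and let $k\to\infty$. Since $[F:\QQ]=d\kappa$, we obtain \eqref{riemann}.

For the last assertion, take $b=1$ and a free $\hb$ with $H$ ample. Then $v_1(t)\geq H^n>0$ whenever $\fb_t\neq0$, while $\volhat(\lb+\hb)$ is finite.
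\end{proof}

\section{Proof of Theorem A and Theorem B}

\subsection{A geometric bound}

\begin{prop}\label{geom}
Let $Y$ be a smooth connected projective variety of dimension $n\geq1$ over an algebraically closed field of characteristic zero. Let $M$ be nef, and let $H$ be base-point-free with $H^n>0$. Then
$$
h^0(M)\leq\frac{(M+nH)^n}{n!}.
$$
If $M\cdot H^{n-1}\leq(K_Y+(n-1)H)\cdot H^{n-1}$, then
$$
h^0(M)\leq\frac{(M+(n+1)H)^n}{2\,n!}.
$$
\end{prop}

\begin{proof}
Put $(e,c_n)=(1,n)$ in the first case and $(e,c_n)=(2,n+1)$ in the second. We argue by induction on $n$.

For $n=1$, we have $h^0(M)\leq\deg M+1$. If $\deg M\leq\deg K_Y$, Clifford's theorem and Riemann--Roch give $h^0(M)\leq\frac12\deg M+1$. This suffices, since $\deg H\geq1$.

Let $n\geq2$ and $h^0(M)>0$. Let $m$ be the largest integer with $h^0(M-mH)>0$. For $0\leq j\leq m$, write
$$
|M-jH|=|Q_j|+Z_j,
$$
where $Z_j$ is the fixed part. Blowing up $Y$ changes neither the hypotheses nor the conclusions, so we may assume that every $|Q_j|$ is base-point-free. Since $|H|$ has no base points, $Z_j\leq Z_{j+1}$. Thus $Q_j-Q_{j+1}-H$ is effective for $j<m$.

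A general $D\in|H|$ is smooth and connected by Bertini's theorem. In the second case,
$$
Q_j|_D\cdot H|_D^{n-2}\leq M\cdot H^{n-1}\leq(K_D+(n-2)H|_D)\cdot H|_D^{n-2}.
$$
So the induction hypothesis applies to $Q_j|_D$ in both cases. Put $R_j=Q_j+c_{n-1}H$. Restriction to $D$ gives
$$
h^0(M-jH)-h^0(M-(j+1)H)\leq h^0(D,Q_j|_D)\leq\frac{R_j^{n-1}\cdot H}{e\,(n-1)!}.
$$

On the other hand, $(R_j+H)^n\geq R_j^n+nR_j^{n-1}\cdot H$, and $R_j^n\geq(R_{j+1}+H)^n$ for $j<m$. Hence
$$
(M+c_nH)^n\geq(R_0+H)^n\geq n\sum_{j=0}^mR_j^{n-1}\cdot H\geq e\,n!\,h^0(M).\qedhere
$$
\end{proof}

\subsection{Arbitrary varieties}

We prove Theorem A. Take $A=0$. Put $(e,c)=(1,n)$ in case (1) and $(e,c)=(2,n+1)$ in case (2). Lemma \ref{decomp} and Proposition \ref{geom} give $\dim V^t_0\leq v_c(t)/(e\,n!)$ for all $t>0$. By Theorem \ref{volume},
$$
\lhat(\lb,0)\leq\frac{\volhat(\lb+c\hb)}{e\,(n+1)!}.
$$
Proposition \ref{compare}(1) completes the proof.

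\subsection{Irregular varieties}\label{irr}

We prove Theorem B. Fix $t$ with $\fb_t\neq0$, and let $Y$ be as in \S3.1. Let $\nu:Y_N\to Y$ be the pull-back of $[N]:A\to A$, and let $a_N:Y_N\to A$ be the other projection. The map $\nu$ is \'etale of degree $N^{2q}$, and
$$
H^0(Y_N,\nu^*M_t)=\bigoplus_{\alpha\in A^\vee[N]}H^0(Y,M_t+\alpha).
$$

The line bundle $H_N=a_N^*\Theta$ is base-point-free, and $N^2H_N$ is numerically equivalent to $\nu^*H$. In particular it is big on each connected component of $Y_N$. We also have $K_{Y_N}=\nu^*K_Y$. So if $L$ is special with respect to $H$, then $\nu^*M_t$ is special with respect to $H_N$ on each component. Apply Proposition \ref{geom} to each component and add:
\begin{equation}\label{average}
\frac1{N^{2q}}\sum_{\alpha\in A^\vee[N]}h^0(M_t+\alpha)\leq\frac{(M_t+cN^{-2}H)^n}{e\,n!}.
\end{equation}
Now use Lemma \ref{decomp}, integrate over $t$, and apply Theorem \ref{volume} with $b=c/N^2$. This proves (1).

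For (2), write $h^0_a(M)$ for the minimum of $h^0(M+\alpha)$ over $A^\vee(\Kb)$. By semicontinuity, it is attained on a dense open subset. Letting $N\to\infty$ in \eqref{average}, we recover Barja's inequality
$$
h^0_a(M_t)\leq\frac{v_0(t)}{e\,n!}.
$$

Fix $\delta>0$. By Theorem \ref{volume}, only finitely many $j\geq1$ have $\fb_{j\delta}\neq0$. Let $U$ be the dense open subset on which $h^0(L+\alpha)$ and the finitely many functions $h^0(M_{j\delta}+\alpha)$ take their minimal values. Both $\dim V^t_\alpha$ and $v_0(t)$ are nonincreasing in $t$. So every torsion point $\alpha\in U$ satisfies
\begin{align*}
\lhat(\lb,\alpha)
&\leq\kappa\delta\,h^0_a(L)+\frac{\kappa}{e\,n!}\sum_{j\geq1}\delta\,v_0(j\delta)\\
&\leq\kappa\delta\,h^0_a(L)+\frac{\kappa}{e\,n!}\int_0^\infty v_0(t)\,dt
\ \leq\ \kappa\delta\,h^0_a(L)+\frac{\volhat(\lb)}{e\,(n+1)!}.
\end{align*}
It remains to choose $\delta$ with $\kappa\delta\,h^0_a(L)\leq\epsilon$.

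\section{Proof of Theorem C, Theorem D and Theorem E}

\subsection{The Severi inequality}

Cover $X_\sigma(\CC)$ by finitely many coordinate balls, each relatively compact in a larger one. On the larger balls every unitary flat line bundle is isometrically trivial. The mean value inequality therefore bounds $\|s\|_{\sup}/\|s\|_{\rm nat}$ independently of $\alpha$. Also $h^0(K_X)>0$, since $a$ is generically finite onto its image. So $\gamma_\sigma$ is a real number.

At each embedding of $F$ above $\sigma$, give $H^0(\CX_F,\omega+\alpha)$ the norm $e^{\gamma_\sigma}\|\cdot\|_{\rm nat}$. If this module is nonzero, it is a small module of $\wb+\alpha$. By Proposition \ref{compare}(2),
$$
\hF(\alpha)-h^0(K_X+\alpha)\,\gamma\leq\lhat(\wb,\alpha).
$$

The bundle $K_X$ is special, so Theorem B(2) applies with $e=2$. Shrink $U$ so that $h^0(K_X+\alpha)=\chi$ on $U$. We get
$$
\chihat_a(\CX)-\chi\gamma\leq\frac{\volhat(\wb)}{2\,(n+1)!}+\epsilon
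$$
for every $\epsilon>0$. For nef $\wb$, one has $\volhat(\wb)=\wb^{\,n+1}$ by \cite{Mo}. This proves Theorem C.

\subsection{Double covers of abelian schemes}

We prove Theorem D. Choose $K$ and an abelian scheme $\CA$ over $O_K$ of relative dimension $n$, for example a power of an elliptic curve with complex multiplication. Let $\CH$ be a sufficiently ample line bundle on $\CA$, trivialized along the zero section. In each fiber above $2$, fix a closed point off the zero section. Choose $f_0,f_1\in H^0(\CA,2\CH)$ as follows:
\begin{itemize}
\item $f_0$ vanishes along the zero section and has a smooth divisor on $A$;
\item $f_1$ vanishes nowhere on the zero section, and its restriction to each fiber above $2$ vanishes to order exactly one at the chosen point.
\end{itemize}
They exist by Bertini's theorem and Serre's vanishing theorem.

For a large even integer $j$, let $a_j:\CX_j\to\CA$ be the double cover
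$$
y^2=jf_0+f_1.
$$
The right-hand side is nonzero on every fiber, and it is not a square on the geometric fibers above $2$. So the fibers of $\CX_j$ are geometrically reduced. The generic fiber is smooth and geometrically connected. Hence $\CX_j$ is normal. It is Gorenstein, with
$$
\omega_j=a_j^*\CM,\qquad\CM=\CH+\omega_{\CA/O_K},\qquad\chi=H^n/n!.
$$
A local section $s$ of $M$ corresponds to the $n$-form $s/2y$.

Fix a metric making $\mb$ nef, and put $\wb_j=a_j^*\mb(\frac12\log j)$. This is nef, and
\begin{equation}\label{exvol}
\volhat(\wb_j)=2\,\mb^{n+1}+(n+1)\,\kappa\,H^n\log j.
\end{equation}

Over $\CC$, put $z=y/\sqrt j$. The equation becomes $z^2=f_0+f_1/j$, and the form $s/2z$ has norm $\|s\|$. Thus the manifolds $X_{j,\sigma}(\CC)$, with their metrics, belong to a smooth proper family over a neighborhood of $1/j=0$. The mean value estimate is uniform in this family, so $\gamma\leq C$. Here and below, $C$ denotes constants independent of $j$ and $\alpha$.

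Let $\mathcal P$ be the Poincar\'e bundle on $\CA\times\CA^\vee$ with its canonical metric. The direct image of $\CM+\mathcal P$ on $\CA^\vee$ is a vector bundle of rank $\chi$, whose formation commutes with base change. It has a continuous $L^2$-metric. Hence
$$
\alpha\longmapsto\frac1{[F:K]}\,\deghat\big(H^0(\CA_{O_F},\CM+\alpha),L^2\big)
$$
is a Weil height on $A^\vee$, and so it is bounded on torsion points.

The pull-back of this lattice has finite index in $H^0(\CX_{j,F},\omega_j+\alpha)$ when $\alpha\neq0$, since both have rank $\chi$. Moreover,
$$
\|s/2y\|_{\rm nat}=j^{-1/2}\|s/2z\|_{\rm nat}\leq Cj^{-1/2}\|s\|_{L^2}.
$$
It follows that $\chihat_{a_j}(\CX_j)\geq\frac12\chi\kappa\log j-C$. Therefore
$$
2\,(n+1)!\,\big(\chihat_{a_j}(\CX_j)-\chi\gamma\big)\geq(n+1)\,\kappa\,H^n\log j-C.
$$
Together with \eqref{exvol} and Theorem C, this proves Theorem D.

\subsection{Fibrations over a curve}\label{ff}

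We prove Theorem E. Now $K=\CC(B)$ and $\kappa=1$. Let $a:X\to A$ be the generic fiber of the given morphism, and let $L=K_X$.

A torsion point $\alpha\in A^\vee(\Kb)$ extends to a section of the dual abelian scheme over a connected finite \'etale cover $B'\to B$, of degree $d$ say. It gives a torsion line bundle on $\CY'=\CY\times_BB'$. Let $f':\CY'\to B'$ be the projection, and put
$$
\CE_\alpha=f'_*(K_{\CY'/B'}+\alpha).
$$

The higher direct images of $K_{\CY'}+\alpha$ are torsion-free. This is Koll\'ar's theorem \cite{Ko}, applied to an \'etale cover that trivializes $\alpha$. By \cite{GL}, they therefore vanish for $\alpha$ in a dense open subset of $A^\vee$. For such $\alpha$, Riemann--Roch gives
$$
d\,\chi(K_\CY)=\chi(K_{\CY'}+\alpha)=\deg\CE_\alpha+d\,\chi(K_B)\chi(K_{Y_b}).
$$
Thus $\deg\CE_\alpha=d\,\chi_f$.

For any torsion point $\alpha$, let $\CE^t_\alpha$ be the step of the Harder--Narasimhan filtration of $\CE_\alpha$ that collects the slopes greater than $dt$. Let $V^t_\alpha$ be its geometric generic fiber. For general $\alpha$ we then have
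\begin{equation}\label{ffchi}
\chi_f\leq\int_0^\infty\dim V^t_\alpha\,dt.
\end{equation}

Define $\fb_t$, $M_t$ and $v_b$ as in \S3, where ``free'' now means globally generated on $\CY$. Lemma \ref{decomp} is unchanged. We check that Theorem \ref{volume} holds with $\vol$ in place of $\volhat$.

Take the $t_j$ rational and $N$ a multiple of their denominators. Let $P$ be the preimage in $B'$ of a fixed point of $B$. Replace ``integral of norm at most $e^{-u}$'' by ``regular after twisting by $-uP$''. The three steps are then justified as follows.
\begin{itemize}
\item In Step 1, the bundle $\Sym^k(\CE^t_\alpha)(-ktP)$ is globally generated for large divisible $k$. Indeed, in characteristic zero its minimal slope is $k(\mu_{\min}(\CE_\alpha^t)-dt)$, which tends to infinity. This replaces Lemma \ref{powers}.
\item In Step 2, let $\mathcal G$ be a vector bundle on $B'$, and let $0=u_0\leq\dots\leq u_m$ be integers. Suppose that the sections of $\mathcal G(-u_jP)$ generate a subsheaf of rank $r_j$, and put $r_{m+1}=0$. Then $\mathcal G$ contains $\bigoplus_{j\geq1}\CO(u_jP)^{r_j-r_{j+1}}$. Hence
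$$
h^0(\mathcal G)\geq d\sum_{j=1}^m r_j(u_j-u_{j-1})-g(B')\,\rank\mathcal G.
$$
This replaces \eqref{lower}.
\item In Step 3, twisting by a fixed multiple of $P$ changes $h^0$ by $O(k^n)$, and pulling back to $\CY'$ multiplies volumes by $d$.
\end{itemize}

The proof of Theorem B(2) in \S\ref{irr} uses only Lemma \ref{decomp}, Theorem \ref{volume}, and geometry over $\Kb$. So for every $\epsilon>0$ and every general torsion point $\alpha$,
$$
\int_0^\infty\dim V^t_\alpha\,dt\leq\frac{\vol(K_{\CY/B})}{2\,(n+1)!}+\epsilon.
$$
Combining this with \eqref{ffchi} and letting $\epsilon\to0$ proves Theorem E.

\end{document}
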